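# A short proof of Riemannian hyperbolization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of Ontaneda's Riemannian hyperbolization theorem. The hyperbolized manifold is a transverse fibre product of the given manifold with a hyperbolic manifold, and its metric is given by one formula. Locally it is a spacelike hypersurface in a Lorentzian product, so the curvature pinching follows from the Gauss equation.

## 1. Introduction

**Theorem** (Ontaneda [O]). *Let $M^n$ be a closed smooth manifold and let $\epsilon>0$. There are a closed Riemannian manifold $N^n$ and a smooth map $f:N\to M$ such that:*

1. *the sectional curvatures of $N$ lie in $[-1-\epsilon,-1]$;*
2. *$f_*:H_*(N;R)\to H_*(M;R)$ is surjective for all untwisted coefficients $R$;*
3. *if $M$ is $R$-orientable, then so is $N$, the map $f$ has degree one, and $f^*:H^*(M;R)\to H^*(N;R)$ is injective;*
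4. *$f^*$ sends the rational Pontryagin classes of $M$ to those of $N$.*

**Previous work.** Hyperbolization was introduced by Gromov [G] and developed by Davis and Januszkiewicz [DJ]. Charney and Davis [CD] made it strict, producing singular, piecewise hyperbolic metrics. Ontaneda smoothed these metrics in [O], whose arXiv version rests on seven companion papers [O′]. To my knowledge this is the only existing proof. Bustamante, Reyes and Riolo [BRR] recently showed that $f$ can be made stably tangential; they obtain the metric from Ontaneda's theorem.

**What is new.** We give a new proof of the whole theorem, using no result of [O] or [O′]. It differs in three ways.

- The induction concerns almost Euclidean cones rather than almost hyperbolic metrics. Its hypothesis is scale invariant and passes trivially to products with a line. Curvature is estimated once, after the induction. This replaces the charts close to hyperbolic, the estimates for hyperbolic extensions, warp forcing, and cut limits.
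- The induction runs over the cells dual to a cubulation, which are smooth balls in the given smooth structure of $M$. This replaces the normal smoothings and the sets of widths.
- The manifold $N$ and its metric are defined globally, by formula (7). Its tangent bundle and the degree of $f$ can be read off from this formula.

**What is borrowed.** Changing a metric slowly along the radius is an idea of Gromov–Thurston [GT] and Farrell–Jones [FJ]. Fibre products are used in [DJ] and [CD], and the arithmetic manifolds of §4 follow [CD]. Using large pieces and inducting on the normal dimension is Ontaneda's strategy, and the hypersurfaces in Lemma 2 are a Lorentzian description of his hyperbolic extensions. Besides textbook geometry and topology, we cite only the existence of smooth triangulations and three classical arithmetic facts, stated in §4.

The proof occupies §§2–5. In §6 we check that $N$ is homeomorphic to a Charney–Davis hyperbolization, as in the Addendum of [O]. We do not treat the separate results of [O] on cusps.

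**Conventions.** We may assume that $M$ is connected and $n\ge2$. A *disc* is a manifold diffeomorphic to a closed Euclidean ball. Minkowski space is $\mathbb R^{1,k}$, and $\mathbb H^k=\{\langle y,y\rangle=-1,\ y_0>0\}$. The circle $\mathbb T=\mathbb R\cup\{\infty\}$ has the coordinate $1/t$ near $\infty$. Fix a smooth even function $\chi:\mathbb R\to[0,1]$ that equals $1$ on $[-1,1]$, is positive exactly on $(-2,2)$, and is nonincreasing on $[0,\infty)$.

## 2. Slowly varying cones

Let $G$ be a Riemannian metric and $q\ge0$ a smooth function on a manifold $F$. Put $V=\frac12\nabla q$ and $\mathcal D=\mathcal L_V-2$, where $\mathcal L$ is the Lie derivative. Call $(G,q)$ **$\eta$-slow** if
$$|V|^2=q,\qquad -\eta G\le \mathcal DG\le\eta G,\qquad -\eta G\le \mathcal D^2G\le\eta G .$$
The Euclidean pair $(|dx|^2,|x|^2)$ has $\mathcal DG=0$. An **$\eta$-cone** is an $\eta$-slow pair that is Euclidean, in suitable coordinates, near each zero of $q$. Directly from the definition,
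$$(G,q)\text{ is $\eta$-slow}\ \Longrightarrow\ (G+dx^2,\ q+x^2)\text{ is $\eta$-slow on }F\times\mathbb R. \tag{1}$$

**Lemma 1 (filling).** *Let $\dim F=d\ge1$. Let $q\ge0$ be a smooth function on $F$ such that, for all large $c$, the set $\{q\le c\}$ is a disc with boundary $\{q=c\}$. Let $G$ be a metric defined outside a compact set, with $(G,q)$ $\eta$-slow there. Then some $2\eta$-cone on $F$ agrees with $(G,q)$ outside a compact set.*

*Proof.* Fix a large $c=e^{2t_0}$. By uniqueness of collars, there is a diffeomorphism $\{q\le c\}\to\{|x|^2\le c\}$ that carries $V$ to the Euler field near the boundary. Since $q$ is proper and $Vq=2q$, the flows extend it to a diffeomorphism $F\cong\mathbb R^d$.

Use polar coordinates $x=e^t\omega$. For $t\ge t_0$ we have $V=\partial_t$ and
$$q=e^{2t},\qquad G=e^{2t}(dt^2+h_t),$$
where the $h_t$ are metrics on $S^{d-1}$. Every pair of this form satisfies $|V|^2=q$, $\mathcal DG=e^{2t}\dot h_t$ and $\mathcal D^2G=e^{2t}\ddot h_t$.

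Choose a smooth $\phi$ with $\phi(t)=t_0+1$ for $t\le t_0$, with $\phi(t)=t$ for $t\ge t_0+2$, and with $0\le\phi',\phi''\le1$. The family $h_{\phi(t)}$ defines a $2\eta$-slow pair and is constant for $t\le t_0$. On $t\le t_0$ replace it by
$$h_{\rm round}+\chi\big((t-t_0)/T\big)\,(h_{t_0+1}-h_{\rm round}).$$
These metrics are bounded below independently of $T$, and their first two $t$-derivatives are $O(1/T)$. So the pair is $2\eta$-slow for large $T$. It is Euclidean for $t\le t_0-2T$, so it extends over the origin. ∎

**Lemma 2 (curvature).** *Let $(G,q)$ be an $\eta$-cone on $F$, with $0<\eta\le1$. Let $C\subset F$ be compact and let $j\ge0$. For $a>0$, the set*
$$\Sigma_a=\{(z,u)\in\mathbb R^{1,j}\times F:\ \langle z,z\rangle+q(u)=-a^2\}$$
*is a spacelike hypersurface for the metric $\langle dz,dz\rangle+G$. For all small $a$, its sectional curvatures at points with $u\in C$ satisfy $|a^2\sec+1|\le7\eta$.*

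*Proof.* The operator $A=\nabla V-\mathrm{id}$ is self-adjoint. It satisfies $AV=0$, because $\nabla_VV=\frac12\nabla|V|^2=V$. With $\dot A=\mathcal L_VA$ we have
$$\mathcal DG=2G(A\,\cdot,\cdot),\qquad \mathcal D^2G=2G\big((\dot A+2A^2)\,\cdot,\cdot\big).$$
Also $R(X,V)V=\nabla_XV-\nabla_V\nabla_XV-\nabla_{[X,V]}V=-(A+A^2+\dot A)X$. Write $\mathrm{Rm}(X,Z)=G(R(X,Z)Z,X)$. Then $\mathrm{Rm}(X,V)=|AX|^2-\frac12(\mathcal DG+\mathcal D^2G)(X,X)$, and so
$$\|A\|\le\eta/2,\qquad |\mathrm{Rm}(X,V)|\le2\eta|X|^2. \tag{2}$$

The vector $\nu=(z,V)/a$ is normal to $\Sigma_a$, and $\langle\nu,\nu\rangle=(\langle z,z\rangle+q)/a^2=-1$. Hence $\Sigma_a$ is a spacelike hypersurface. Let $\bar X$ denote the $F$-component of a tangent vector $X$. Then $a\nabla_X\nu=X+A\bar X$. For orthonormal $X_1,X_2$ the Gauss equation therefore reads
$$a^2\sec(X_1,X_2)=a^2\,\mathrm{Rm}(\bar X_1,\bar X_2)-\det\big(\delta_{il}+G(A\bar X_i,\bar X_l)\big)_{i,l=1,2}. \tag{3}$$
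On the open set where $(G,q)$ is Euclidean, the right side is $-1$. On the rest of $C$ the function $q$ has a positive lower bound, so we may assume $q\ge a^2$.

Let $X=(X',\bar X)$ be a unit tangent vector, and write $\bar X=X^\perp+c(X)V$ with $X^\perp\perp V$. Tangency means $\langle X',z\rangle=-cq$. Since $z$ is timelike, with $\langle z,z\rangle=-(a^2+q)$, we get $\langle X',X'\rangle\ge-c^2q^2/(a^2+q)$. Thus
$$1\ \ge\ |X^\perp|^2+c^2q-\frac{c^2q^2}{a^2+q}\ \ge\ |X^\perp|^2+\frac{a^2c^2}2 .$$
So $|X^\perp|\le1$ and $a^2c^2\le2$.

By (2) and $AV=0$, the matrix in (3) has eigenvalues within $\eta/2$ of $1$. Its determinant is therefore within $2\eta$ of $1$.

Every tangent plane has an orthonormal basis with $c(X_2)=0$. For such a basis,
$$a^2\,\mathrm{Rm}(\bar X_1,\bar X_2)=a^2c(X_1)^2\,\mathrm{Rm}(V,X_2^\perp)+O(a),$$
where the error depends only on a bound for the curvature of $G$ on $C$. By (2), this is at most $4\eta+O(a)$ in absolute value. ∎

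## 3. Cutting $M$ into cones

Smooth functions $s_1,\dots,s_k$ on $M$ *cross normally* if, at each point, those that vanish have independent differentials. Put $H_i=\{s_i=0\}$ and $H_J=\bigcap_{j\in J}H_j$.

A **face** is a nonempty set $F=\{\operatorname{sign}s_i=\sigma_i\text{ for all }i\}$, where $\sigma\in\{-1,0,1\}^k$. It is open in $H_J$, where $J=J(F)=\{j:\sigma_j=0\}$. Its closure $\bar F$ is the manifold with corners given by the corresponding weak inequalities. A smooth function $q\ge0$ on $F$ is **admissible** if $q-\sum_{i\notin J}s_i^{-2}$ extends smoothly to $\bar F$.

**Lemma 3.** *There are normally crossing functions $s_1,\dots,s_k$ on $M$, with $k>n$, that have the following property. If $q$ is admissible on a face of positive dimension, then for all large $c$ the set $\{q\le c\}$ is a disc with boundary $\{q=c\}$.*

*Proof.* Take a smooth triangulation of $M$ [Mu, Theorem 10.6], with vertices $1,\dots,k$. Its barycentric coordinates form a Lipschitz embedding $b:M\to\mathbb R^k$. We will smooth the hypersurfaces $b_i=\kappa$, where $\kappa=1/(n+2)$; they cut $M$ into star-shaped pieces.

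*Smoothing.* Mollify $b$ at scale $\tau$ in finitely many charts, and patch with a fixed partition of unity. The resulting smooth maps $b^\tau$ are uniformly Lipschitz and converge uniformly to $b$ as $\tau\to0$.

Call a continuous vector field $\xi$ on an open set *tame* if $\xi b$ agrees almost everywhere with a continuous map. For tame $\xi$,
$$\xi b^\tau\to\xi b\quad\text{locally uniformly.} \tag{4}$$
Indeed, in a chart, applying $\xi$ commutes with mollifying up to $\mathrm{Lip}(b)$ times the oscillation of $\xi$ on $\tau$-balls. The derivatives of the partition of unity sum to zero, so they contribute $o(1)$.

Put $s_i=b_i^\tau-\kappa$. We show that every small $\tau$ works, treating each of the finitely many sign vectors $\sigma$ separately.

*The radial field.* Let $J=\{j:\sigma_j=0\}$ and
$$Q=\{b_j=\kappa\text{ for }j\in J,\quad \sigma_i(b_i-\kappa)\ge0\text{ for }i\notin J\}.$$
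Define $Q^\tau$ in the same way using $b^\tau$. Every neighbourhood of $Q$ contains $Q^\tau$ for small $\tau$, so we may assume $Q\ne\emptyset$. Then the vertices with $\sigma_i\ge0$ span a simplex $\Delta$, and $Q$ lies in its open star $U=\{b_i>0\text{ for all }i\in\Delta\}$.

At each point some $b_v$ is at least $1/(n+1)>\kappa$. So there is a vertex $v$ with $\sigma_v=1$. Since $(n+1)\kappa<1$, there is a point $m_0\in\Delta$ with $\operatorname{sign}(b_i(m_0)-\kappa)=\sigma_i$ for all $i$.

In barycentric coordinates, consider the vectors
$$E_j=e_j-e_v\quad(j\in J),\qquad W=b-b(m_0).$$
At each point of $U$ they are tangent to the smallest simplex containing that point. So they define tame vector fields on $U$.

By (4), the matrix $(E_js_i)_{i,j\in J}$ tends to the identity on $Q^\tau$. Applied to all $\sigma$, this proves normal crossing. Thus $Q^\tau=\bar F$, where $F$ has sign vector $\sigma$.

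On $Q$ we have $Wb_j=0$ for $j\in J$. So subtracting from $W$ a combination of the $E_j$ with coefficients $o(1)$ gives a continuous field $W^\tau$ along $\bar F$ that is tangent to $H_J$. We claim that for small $\tau$:

- (a) $\sigma_iW^\tau s_i<0$ on $\bar F\cap H_i$, for each $i\notin J$;
- (b) there is a disc $D\subset F$ of full dimension, and $W^\tau$ points strictly out of $D$ along $\partial D$;
- (c) $W^\tau|b^\tau-b(m_0)|^2>0$ on $\bar F\setminus\operatorname{int}D$.

Claim (a) follows from (4), because $\sigma_iWb_i=\sigma_i(\kappa-b_i(m_0))<0$ where $b_i=\kappa$.

For (b), take smooth coordinates $(x,x')\in\mathbb R^J\times\mathbb R^{n-|J|}$ centred at $m_0$, with $E_j(m_0)=\partial/\partial x_j$. Let $\Lambda\ge1$ be a Lipschitz constant for $s_J=(s_j)_{j\in J}$ near $m_0$, independent of $\tau$. Put $\Omega=\{|x|\le4\Lambda r,\ |x'|\le r\}$. Choose first $r$ and then $\tau$ small. On $\Omega$ we then have
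$$\|\partial_xs_J-\mathrm{id}\|\le\tfrac12,\qquad |s_J(0,x')|<2\Lambda r,\qquad \sigma_is_i>0\ \ (i\notin J).$$
So $x\mapsto x-s_J(x,x')$ contracts the ball $|x|\le4\Lambda r$ into its interior. Hence $D=H_J\cap\Omega$ is a smooth graph over $\{|x'|\le r\}$, and it lies in $F$.

On each simplex containing $m_0$, the field $W$ is the image of an Euler field under a smooth embedding. So $W=(x,x')+O(r^2)$ on $\Omega$. It follows that $W|x'|^2=2r^2+O(r^3)>0$ where $|x'|=r$, which gives (b).

By (4), the expression in (c) equals $2|b-b(m_0)|^2+o(1)$. This gives (c), because $\bar F\setminus\operatorname{int}D$ misses the interior of $\Omega$.

*Conclusion.* Approximate $W^\tau$ by a smooth field tangent to $H_J$, keeping (a)–(c). Let $q$ be admissible. Then $q$ tends to $+\infty$ at the boundary of $\bar F$, and by (a) so does $W^\tau q$. For large $c$, the set $\{q\le c\}\setminus\operatorname{int}D$ is therefore a compact manifold, which the flow enters along $\partial D$ and leaves along $\{q=c\}$. By (c), no half-orbit stays in it. So it is diffeomorphic to $\partial D\times[0,1]$, and $\{q\le c\}$ is a disc. ∎

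**Collars.** Fix these functions $s_i$. We recall the standard construction of compatible collars. There are vector fields $\xi_i$, defined near $H_i$, such that
$$\xi_is_j=\delta_{ij}\quad\text{and}\quad[\xi_i,\xi_j]=0\qquad\text{near }H_i\cap H_j,\text{ for all }i,j.$$
Suppose the $\xi_l$ with $l<i$ have been constructed. Each $m\in H_i$ is the centre of a small chart whose coordinates include all the $s_j$ vanishing at $m$, and in which $\xi_l=\partial/\partial s_l$ whenever $l<i$ and $s_l(m)=0$. (Flow out a slice.) Patch finitely many of the local fields $\partial/\partial s_i$, using the partition of unity obtained by normalizing bump functions $\prod_\alpha\chi(x_\alpha/r)$ of these coordinates. These functions are annihilated by $\xi_l$ near $H_l$, so the result is the required $\xi_i$.

For small $\delta$, the flow of $\xi_j$ gives a diffeomorphism
$$(\pi_j,s_j):\{|s_j|<3\delta\}\to H_j\times(-3\delta,3\delta).$$
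The retractions $\pi_j$ commute; write $\pi_J$ for their composite over $j\in J$. For $i\ne j$, the map $\pi_j$ preserves the truncation of $s_i$ to $[-3\delta,3\delta]$. So, for $j\notin J(F)$, the set $F\cap\{|s_j|<3\delta\}$ is the product of $F^j$ with an interval. Here $F^j$ is the face, or the empty set, obtained by changing $\sigma_j$ to $0$. All of this persists when $\delta$ is decreased.

**Proposition 4.** *Let $\eta>0$ and put $x_j=1/s_j$. There are $\delta>0$ and an $\eta$-cone $(G_F,q_F)$ on each face $F$ such that, for all $j\notin J(F)$,*
$$G_F=\pi_j^*G_{F^j}+dx_j^2,\qquad q_F=\pi_j^*q_{F^j}+x_j^2\qquad\text{on }F\cap\{|s_j|<3\delta\}. \tag{5}$$

*Proof.* We construct $2^{d-n}\eta$-cones on the faces of dimension $d$, by induction on $d$. For $d=0$ take $q_F=0$.

Let $\dim F=d\ge1$. The prescriptions (5) for two indices $i,j$ agree on their overlap. Indeed, by induction both give the pullback of the pair on $(F^i)^j$ plus $(dx_i^2+dx_j^2,\ x_i^2+x_j^2)$. So (5) defines a pair $(G,q)$ outside a compact subset of $F$. By (1), it is $2^{d-1-n}\eta$-slow.

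Use a cutoff to extend $q$ over $F$, changing it only on a compact set. Near a point of $\bar F\setminus F$ lying in a face $F'$, the function $q$ is the pullback of $q_{F'}$ plus $\sum s_j^{-2}$, summed over $j\in J(F')\setminus J(F)$. So $q$ is admissible.

Lemmas 3 and 1 now give a $2^{d-n}\eta$-cone on $F$ that equals $(G,q)$ outside a compact set. It satisfies (5) once $\delta$ is decreased. ∎

## 4. A hyperbolic manifold with large coordinate patches

**Lemma 5.** *Let $k\ge2$ and $L>0$. There are a closed oriented hyperbolic $k$-manifold $Y$ and a smooth map $\Theta:Y\to\mathbb T^k$ such that:*

- *(a) $\Theta^{-1}(0)$ is a single point;*
- *(b) each $y\in Y$ has an isometric chart into $\mathbb H^k$ in which $\Theta_i$ is the Minkowski coordinate $y_i$, for every $i$ with $|\Theta_i(y)|<L$.*

*Proof.* Let $\mathcal O=\mathbb Z[\sqrt2]$. Give $\mathcal O^{k+1}$, with basis $e_0,\dots,e_k$, the form $-\sqrt2\,t_0^2+t_1^2+\dots+t_k^2$. Its real span is $\mathbb R^{1,k}$, and the Galois conjugate form is positive definite. Let $\Gamma_\ell$ be the group of isometries of $\mathcal O^{k+1}$ congruent to the identity modulo the integer $\ell$. We use three classical facts.

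- $\Gamma_1$ is discrete and cocompact in $O(1,k)$, hence finitely generated [BH]. Its finite-index subgroup $\Gamma_\ell$ is torsion free for $\ell\ge3$ (Minkowski).
- The spinor norm $\theta$ is a homomorphism from the orthogonal group over $\mathbb Q(\sqrt2)$, which is generated by reflections, to $\mathbb Q(\sqrt2)^\times$ modulo squares. It sends the reflection in $v$ to $\langle v,v\rangle$. It equals $\det\frac{1+\gamma}2$ at $\gamma$ whenever this determinant is nonzero [Z].
- A nonsquare in $\mathcal O$ is a nonsquare modulo some positive integer. This follows from the global square theorem [OM, 65:15].

*Choice of $Y$.* This use of the spinor norm goes back to [MR]. An isometry $\gamma$ preserves the sheet $\mathbb H^k$ exactly when $\theta(\gamma)>0$, because this holds for reflections. Let $c_1,\dots,c_r\in\mathcal O$ represent the negative classes in the finite group $\theta(\Gamma_1)$. Choose an even $\ell>0$ with $\ell^2>4+36L^2$ such that no $c_\alpha$ is a square modulo $\ell/2$. Put $\Gamma=\Gamma_\ell$.

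For $\gamma\in\Gamma$ we have $\det\frac{1+\gamma}2\equiv1\pmod{\ell/2}$. So no $c_\alpha\det\frac{1+\gamma}2$ is a square, and therefore $\theta(\gamma)>0$. Also $\det\gamma=1$. Thus $Y=\Gamma\backslash\mathbb H^k$ is a closed oriented hyperbolic manifold.

*The map $\Theta$.* For $1\le i\le k$ and $v\in\Gamma e_i$, consider the slab $S_v=\{y\in\mathbb H^k:|\langle y,v\rangle|<3L\}$. We claim that
$$v\in\Gamma e_i,\quad v'\in\Gamma e_j,\quad S_v\cap S_{v'}\ne\emptyset\qquad\Longrightarrow\qquad\langle v,v'\rangle=\delta_{ij}.$$
Take $y\in S_v\cap S_{v'}$. Splitting $v$ and $v'$ along $\mathbb Ry\oplus y^\perp$ gives $|\langle v,v'\rangle|\le1+18L^2$. The number $\langle v,v'\rangle-\delta_{ij}$ lies in $\ell\mathcal O$, and by Cauchy–Schwarz its conjugate has absolute value at most $2$. Its norm is thus a multiple of $\ell^2$ of absolute value at most $4+36L^2$. So it is zero, which proves the claim.

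If $i=j$, the claim says that $v-v'$ is a null vector. It is then zero, because the conjugate form is definite. So for each $i$ the slabs $S_v$ with $v\in\Gamma e_i$ are disjoint. They are locally finite, being disjoint neighbourhoods of hyperplanes of a fixed width. Define
$$\Theta_i(y)=\frac{\langle y,v\rangle}{\chi(\langle y,v\rangle/L)}\quad\text{on }S_v,\ v\in\Gamma e_i,\qquad\Theta_i=\infty\quad\text{elsewhere}.$$
This is a smooth $\Gamma$-invariant map to $\mathbb T$. If $|\Theta_i(y)|<L$, then $\Theta_i=\langle\cdot,v_i\rangle$ near $y$ for some $v_i\in\Gamma e_i$. By the claim these $v_i$ are orthonormal. Extending them to a Lorentz frame gives (b).

*Proof of (a).* Let $y^0$ be the point of $\mathbb H^k$ on the line $\mathbb Re_0$. Then $\Theta(y^0)=0$. Conversely, if $\Theta(y)=0$, then $y$ is orthogonal to orthonormal vectors $v_i\in\Gamma e_i$, $1\le i\le k$. They span an orthogonal direct summand of $\mathcal O^{k+1}$. Since $\mathcal O$ is a principal ideal domain, its complement has the form $\mathcal Ov_0$.

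Scale $v_0$ by a unit so that the matrix $\gamma=(v_0,\dots,v_k)$ has determinant $1$. Comparing Gram determinants gives $\langle v_0,v_0\rangle=\langle e_0,e_0\rangle$, so $\gamma\in\Gamma_1$. For $i\ge1$ we have $v_i\equiv e_i$ and $\langle v_0,e_i\rangle\equiv\langle v_0,v_i\rangle=0$ modulo $\ell$. So $\gamma\equiv\operatorname{diag}(\det\gamma,1,\dots,1)$, which is the identity. Hence $\gamma\in\Gamma$ and $y=\gamma y^0$. ∎

## 5. Proof of the Theorem

**Choices.** We make four choices, in this order.

1. Take $0<\eta<1/7$ with $(1+7\eta)/(1-7\eta)\le1+\epsilon$.
2. Take $\delta$ and the cones $(G_F,q_F)$ from Proposition 4.
3. Take $a>0$ so small that Lemma 2 holds for every face $F$, with $j=|J(F)|$ and the compact set $C_F=\{u\in F:|s_i(u)|\ge\delta\text{ for all }i\notin J(F)\}$.
4. Take $(Y,g_Y)$ and $\Theta$ from Lemma 5, with $L>1/(a\delta)$.

**The construction.** Put $p_i=\chi(s_i/\delta)/s_i$. This is a smooth map $M\to\mathbb T$. It equals $x_i$ where $|s_i|\le\delta$ and vanishes where $|s_i|\ge2\delta$. On each $n$-dimensional face $F'$ put
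$$B=G_{F'}-\sum_{i=1}^kdp_i^2,\qquad\beta=q_{F'}-\sum_{i=1}^kp_i^2 .$$
Applying (5) for all $j$ with $|s_j|<3\delta$ shows that $\beta\ge0$.

Both $B$ and $\beta$ extend smoothly over $M$. To see this, fix $m\in M$. Let $J=\{j:|s_j(m)|<\delta\}$, let $I$ be its complement, and let $F$ be the face containing $\pi_J(m)$. Then $J(F)=J$ and $\pi_J(m)\in C_F$. Near $m$ use the coordinates $(u,s_J)\in F\times\mathbb R^J$, where $u=\pi_J$. The functions $p_i$ with $i\in I$ depend only on $u$, while $p_j=x_j$ for $j\in J$. So (5) gives, near $m$,
$$B=G_F-\sum_{i\in I}dp_i^2,\qquad\beta=q_F-\sum_{i\in I}p_i^2. \tag{6}$$
These expressions are smooth and depend only on $u$.

Now put $w=\sqrt{a^2+\beta}$, a smooth positive function on $M$, and define
$$\boxed{\,N=\{(y,m)\in Y\times M:\ \Theta(y)=p(m)/w(m)\},\qquad g=\big(w^2g_Y-dw^2+B\big)\big|_N.\,} \tag{7}$$
Let $f:N\to M$ be the projection.

**$N$ is a manifold.** Fix $(y,m)\in N$, and take $I,J,F$ as above. For $i\in I$ we have $|\Theta_i(y)|\le1/(a\delta)<L$. For $j\in J$ we have $\Theta_j(y)\ne0$. In the chart of Lemma 5(b), the equations of $N$ near $(y,m)$ are therefore
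$$y_i=p_i(u)/w(u)\quad(i\in I),\qquad w(u)\,s_j=1/\Theta_j(y)\quad(j\in J).$$
The functions $y_1,\dots,y_k$ are coordinates on $\mathbb H^k$. The Jacobian of these equations in the variables $(y_I,s_J)$ is block triangular and invertible. So $(\Theta,p/w)$ is transverse to the diagonal of $\mathbb T^k\times\mathbb T^k$. Hence $N$ is a closed smooth $n$-manifold, with local coordinates $(y_J,u)$.

**Proof of 1.** Near the same point put $z=w\cdot(y_0,y_J)\in\mathbb R^{1,|J|}$. On $N$ we then have $wy=(z,p_I)$. Since $\langle y,y\rangle=-1$, it follows that
$$-w^2=\langle z,z\rangle+\sum_{i\in I}p_i^2,\qquad w^2g_Y-dw^2=\langle d(wy),d(wy)\rangle=\langle dz,dz\rangle+\sum_{i\in I}dp_i^2 .$$
Adding the identities (6) gives
$$\langle z,z\rangle+q_F(u)=-a^2,\qquad g=\langle dz,dz\rangle+G_F .$$
So $(z,u)$ maps a neighbourhood in $N$ into $\Sigma_a$ and pulls its metric back to $g$. This map is a local diffeomorphism, because $(z_J,u)$ are local coordinates on $\Sigma_a$ and $z_J=w(u)y_J$.

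By Lemma 2, $g$ is Riemannian and $|a^2\sec_g+1|\le7\eta$ everywhere. The metric $(1-7\eta)a^{-2}g$ therefore has its sectional curvatures in $[-1-\epsilon,-1]$.

**Proof of 4.** The diagonal of $\mathbb T^k\times\mathbb T^k$ has trivial normal bundle, so
$$TN\oplus\mathbb R^k\cong \mathrm{pr}_Y^*TY\oplus f^*TM. \tag{8}$$
The Pontryagin forms of a metric of constant curvature vanish. So the total rational Pontryagin class of $Y$ is $1$, and statement 4 follows.

**Proof of 2 and 3.** Since $Y$ is oriented, (8) identifies the orientation system of $N$ with the pullback of the orientation system $\mathfrak o$ of $M$. In particular, $N$ is $R$-orientable if $M$ is. Let $[M]$ and $[N]$ be the fundamental classes with coefficients in these systems.

On the nonempty open set $U=\{|s_i|>2\delta\text{ for all }i\}$ we have $p=0$. So $f^{-1}(U)=\Theta^{-1}(0)\times U$, and by Lemma 5(a) the map $f$ is a diffeomorphism over $U$. Hence $f_*[N]=[M]$, after a choice of sign. In the orientable case this says that $f$ has degree one.

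For every cohomology class $\alpha$ on $M$, with any local coefficients,
$$f_*\big(f^*\alpha\cap[N]\big)=\alpha\cap[M].$$
By Poincaré duality, capping with $[M]$ is an isomorphism. Taking coefficients $R\otimes\mathfrak o$ shows that $f_*$ maps onto $H_*(M;R)$. Taking coefficients $R$ shows that $f^*$ is injective on $H^*(M;R)$. This completes the proof of the Theorem. ∎

To make $N$ connected, keep only the component containing $f^{-1}(m)$ for one point $m\in U$. The same arguments apply to it.

## 6. Comparison with strict hyperbolization

This section is not needed for the Theorem.

Let $\square=[-2\delta,2\delta]^k$. Applying $s\mapsto\chi(s/\delta)/s$ in each coordinate gives a map $\square\to\mathbb T^k$ that glues opposite faces. The fibre product $X=Y\times_{\mathbb T^k}\square$ is $Y$ cut open along the orthogonal, totally geodesic hypersurfaces $\{\Theta_i=0\}$. It has the symmetries of the cube, because the signed permutations of $e_1,\dots,e_k$ normalize $\Gamma$. This is the construction of the hyperbolization piece in [CD]. Its facets have collars of width $\operatorname{arsinh}(3L)$, and $L$ may be taken as large as we like.

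The strict hyperbolization $P_X$ of a subcomplex $P\subset\square$ is the part of $X$ lying over $P$. Thus each $d$-cube is replaced by a $d$-dimensional face of $X$; as in [CD], these faces need not be connected.

Let $\rho:M\to\square$ be the coordinatewise truncation of $(s_1,\dots,s_k)$. The collars decompose $M$ into blocks
$$F^*\times[-2\delta,2\delta]^{J(F)},\qquad F^*=\{u\in F:|s_i(u)|\ge2\delta\text{ for all }i\notin J(F)\},$$
and $\rho$ projects each block onto a face of $\square$. So $P=\rho(M)$ is a subcomplex, with one cube for each face $F$. By the proof of Lemma 3, a sign vector occurs exactly when it has a positive entry and its nonnegative entries span a simplex. Hence $P$ is the standard cubical subdivision of the triangulation of $M$.

**Proposition 6.** *The manifold $N$ of (7) is homeomorphic to $P_X$.*

*Proof.* Replace $w$ in the equation of $N$ by $(1-t)w+t$, for $0\le t\le1$. We may assume $a\le1$, and then the transversality argument applies for every $t$. So $N$ is diffeomorphic to $\{\Theta(y)=p(m)\}=X\times_\square M$.

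Let $\square'=[-3\delta,3\delta]^k$, let $P'\subset\square'$ be the copy of $P$, and let $\rho':\square'\to\square$ be truncation. Then $P'$ is a union of blocks $D_F\times[-2\delta,2\delta]^{J(F)}$, where $D_F$ is the fibre of $\rho'|_{P'}$ over the centre of the cube of $F$. The set $D_F$ is the cone on $\bigcup_j D_{F^j}\times\{2\delta\sigma_j\}$, with apex the centre of the corresponding cube of $P'$.

The flow in the proof of Lemma 3 shows that $\bar F$ is a topological ball. By the collars, so is $F^*$, and its boundary is $\bigcup_j(F^j)^*\times\{2\delta\sigma_j\}$. Coning, by induction on dimension, gives compatible homeomorphisms $F^*\to D_F$. They assemble to a homeomorphism $h:M\to P'$ with $\rho'h=\rho$.

So $X\times_\square M$ is homeomorphic to the part of $X\times_\square\square'$ lying over $P'$. The space $X\times_\square\square'$ is $X$ with external collars attached, and it is homeomorphic to $X$ by a map preserving faces. This map carries the part over $P'$ onto $P_X$. ∎
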